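\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\calT}{\mathcal T}
\newcommand{\calS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Positive Vorticity on Simply Connected Domains]
{Positive Vorticity Solutions to the 2D Euler Equations on Arbitrary Bounded\\ Simply Connected Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short proof of a theorem of Han and Zlato\v s: for the 2D Euler equations with bounded non-negative vorticity on a singular domain, fluid particles approach the boundary at most double-exponentially fast, weak solutions are Lagrangian, and they are unique if the initial vorticity is constant near the boundary. The proof rests on one conformally invariant inequality for the Green's function. It uses no regularity of the boundary, so the theorem holds on every bounded simply connected domain.
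\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $\Omega\subseteq\bbR^2$ be a bounded simply connected domain. An ideal fluid filling $\Omega$ has a velocity $u$ and a pressure $p$ that obey the Euler equations
\begin{equation}\label{euler}
\partial_t u+(u\cdot\nabla)u=-\nabla p,\qquad \nabla\cdot u=0,
\end{equation}
together with the no-flow condition $u\cdot n=0$ on $\partial\Omega$. The vorticity $\omega:=\partial_{x_1}u_2-\partial_{x_2}u_1$ then solves
\begin{equation}\label{vort}
\partial_t\omega+u\cdot\nabla\omega=0,
\end{equation}
and it determines the velocity through the stream function $\Psi:=-\Delta^{-1}\omega$, where $\Delta$ is the Dirichlet Laplacian. Namely, $u=-\nabla^\perp\Psi$ with $\nabla^\perp:=(-\partial_{x_2},\partial_{x_1})$.

We work with global weak solutions from the Yudovich class, that is, with bounded vorticity (see Subsection~\ref{S.weak}). Their existence on rough domains is due to G\'erard-Varet and Lacave \cite{GL}. The velocity of such a solution is log-Lipschitz away from $\partial\Omega$, so each $x\in\Omega$ has a unique particle trajectory
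\begin{equation}\label{ode}
\frac d{dt}X_t^x=u(t,X_t^x),\qquad X_0^x=x,
\end{equation}
defined up to the time $t_x\in(0,\infty]$ at which it reaches $\partial\Omega$. A solution is called \emph{Lagrangian} if almost all trajectories exist for all time and $\omega(t,\cdot)$ is the push-forward of the initial vorticity $\omega_0$ under $x\mapsto X_t^x$.

Uniqueness for all bounded $\omega_0$ was proved by Yudovich \cite{Yu} on smooth domains. It was later extended to certain domains whose corners have angles at most $\frac\pi2$ \cite{BDT,DT,LMW}, and by Agrawal and Nahmod \cite{AN} to a class of domains that includes the $C^{1,\alpha}$ ones with $\alpha>\frac12$. On rougher domains one can still obtain uniqueness when $\omega_0$ is constant near $\partial\Omega$, provided that trajectories stay away from $\partial\Omega$. Lacave \cite{La} showed that they do when $\omega\ge0$ and $\partial\Omega$ is $C^{1,1}$ apart from finitely many corners with angles greater than $\frac\pi2$. Solutions of arbitrary sign were treated in \cite{LZ,HZ1} under hypotheses that exclude angles greater than $\pi$. When such angles are present, trajectories of sign-changing solutions can hit the boundary \cite{KZ,LZ}.

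For $\omega\ge0$, the most general result we know of is Theorem~1.1 of Han and Zlato\v s \cite{HZ2}. It covers regulated Lipschitz Jordan domains for which the argument of the tangent vector is the sum of a Dini continuous function and a jump function with absolutely summable jumps. We give a much shorter proof of that theorem, and the proof makes all these hypotheses unnecessary. Throughout, $d(x):={\rm dist}(x,\partial\Omega)$.

\begin{theorem}\label{T}
Let $\Omega\subseteq\bbR^2$ be any bounded simply connected domain, let $0\le\omega_0\in L^\infty(\Omega)$, and let $\omega\ge0$ be a global weak solution from the Yudovich class with initial value $\omega_0$.

{\rm (i)} After a modification of $(\omega,u)$ on a null set, $u$ is continuous on $[0,\infty)\times\Omega$, we have $t_x=\infty$ for all $x\in\Omega$, and \eqref{ode} holds pointwise. For each $t\ge0$, the map $x\mapsto X_t^x$ is an area-preserving homeomorphism of $\Omega$ onto itself, and $\omega(t,X_t^x)=\omega_0(x)$ for a.e.~$x\in\Omega$. If $\omega_0\equiv0$, then $\omega\equiv0$ and $X_t^x\equiv x$. Otherwise, for any $\eps>0$ and all large enough $t$,
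\begin{equation}\label{rate}
\inf_{d(x)\ge\eps}d(X_t^x)\ge\exp\left(-e^{5\|\omega_0\|_{L^\infty}t}\right).
\end{equation}

{\rm (ii)} If ${\rm supp}\,(\omega_0-a)\cap\partial\Omega=\varnothing$ for some $a\ge0$, then there is no other non-negative weak solution with initial value $\omega_0$.
\end{theorem}

{\it Remarks.} 1. This contains \cite[Theorem 1.1]{HZ2}. There the bound corresponding to \eqref{rate} is written with a supremum, and its constant may depend on $\Omega$ and $\|\omega_0\|_{L^1}$. The constant $5$ is universal, but we have not tried to optimize it.
\smallskip

2. Remark 2 after that theorem asks whether there is a planar domain on which a trajectory of a non-negative solution reaches the boundary in finite time. Part (i) shows that no bounded simply connected domain has this property. We do not consider multiply connected domains.
\smallskip

Let us describe the proof and what it takes from earlier work. The use of $\Psi$ as a Lyapunov function is due to Lacave \cite{La}, who was inspired by Marchioro \cite{Ma}. Since $u\cdot\nabla\Psi=0$, only $\partial_t\Psi$ has to be estimated. With $G$ the Green's function of $\Omega$, equation \eqref{vort} formally gives
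\[
|\partial_t\Psi(t,x)|\le\|\omega\|_{L^\infty}\int_\Omega|\nabla_yG(x,y)|\,|\nabla\Psi(t,y)|\,dy,
\]
and this is also the starting point of \cite{HZ2}. There a Riemann mapping is fixed, and both the integral and $\Psi$ are compared with the distance to the boundary of the disc. This takes an integral representation of the Jacobian of the mapping, a rearrangement lemma, and a decomposition of a double integral into many regions.

We instead compare the integral with $\Psi(t,x)$ directly, at the level of kernels. The integral $\int_\Omega|\nabla_yG(x,y)||\nabla_yG(y,z)|\,dy$ is conformally invariant, so we may compute it on the disc with $x$ at the origin, where a few lines bound it by a multiple of $G(x,z)(1+\ln\frac1\eps)+\eps$ for any $\eps\in(0,1]$ (Lemma~\ref{L.key}). Integration against $\omega(t,z)\,dz$ turns $G(x,z)$ into $\Psi(t,x)$, and it turns the error $\eps$ into $\eps\|\omega(t,\cdot)\|_{L^1}$. The choice $\eps\sim\Psi(t,x)$ then gives $|\partial_t\Psi|\lesssim\Psi(1+|\ln\Psi|)$. The Jacobian of the Riemann mapping never has to be estimated.

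The other steps are known arguments, which we include so that no result of \cite{La,LZ,HZ1,HZ2} is needed. Testing the equation with truncations of $G$ is done as in \cite{HZ2}. Transport of the vorticity follows from the commutator argument of DiPerna and Lions \cite{DL}. Part (ii) follows from the argument of Marchioro and Pulvirenti \cite{MP}, whose localized form is \cite[Proposition 3.2]{LZ}.

Section~\ref{S.proof} derives Theorem~\ref{T} from four lemmas, which are proved in Sections~\ref{S.green} and~\ref{S.transport}.

\section{Proof of Theorem \ref{T}}\label{S.proof}

We identify $\bbR^2$ with $\bbC$, write $\bbD$ for the unit disc, and define $R>0$ by $\pi R^2=|\Omega|$. Note that $d\le R$ on $\Omega$.

\subsection{Weak solutions and the stream function}\label{S.weak}

As in \cite{HZ2}, a \emph{global weak solution from the Yudovich class} is a pair $(\omega,u)\in L^\infty((0,\infty);L^\infty(\Omega)\times L^2(\Omega))$ with $\omega=\nabla\times u$ such that for a.e.~$t>0$,
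\begin{equation}\label{tangent}
\int_\Omega u(t,x)\cdot\nabla h(x)\,dx=0\qquad\text{for all $h\in H^1_{\rm loc}(\Omega)$ with $\nabla h\in L^2(\Omega)$},
\end{equation}
and such that for all $\varphi\in C_c^\infty([0,\infty)\times\Omega)$,
\[
\int_0^\infty\!\!\int_\Omega\omega\,(\partial_t\varphi+u\cdot\nabla\varphi)\,dx\,dt=-\int_\Omega\omega_0\,\varphi(0,\cdot)\,dx.
\]
Fix such a solution with $\omega\ge0$, and let $M:=\|\omega\|_{L^\infty((0,\infty)\times\Omega)}$. Using test functions of product form, we can modify $\omega$ on a null set of times so that it is weak-$*$ continuous from $[0,\infty)$ to $L^\infty(\Omega)$, with $\omega(0,\cdot)=\omega_0$. Then $0\le\omega(t,\cdot)\le M$ for all $t$, and
\begin{equation}\label{weak}
\int_\Omega\big(\omega(t,y)-\omega(s,y)\big)\phi(y)\,dy=\int_s^t\!\int_\Omega\omega\,u\cdot\nabla\phi\,dy\,d\tau
\end{equation}
for all $0\le s\le t$ and $\phi\in C_c^\infty(\Omega)$.

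If $\calT:\Omega\to\bbD$ is any Riemann mapping, then the Green's function of $\Omega$ is
\begin{equation}\label{green}
G(x,y)=\frac1{2\pi}\ln\left|\frac{1-\overline{\calT(y)}\,\calT(x)}{\calT(x)-\calT(y)}\right|.
\end{equation}
It is positive and symmetric, and $\{y\in\Omega: G(x,y)\ge c\}$ is compact for any $x\in\Omega$ and $c>0$. The stream function
\[
\Psi(t,x):=\int_\Omega G(x,z)\,\omega(t,z)\,dz
\]
is the $H^1_0(\Omega)$ solution of $-\Delta\Psi=\omega$. For a.e.~$t$, the field $u+\nabla^\perp\Psi\in L^2(\Omega)$ is curl-free, hence a gradient. It is also orthogonal to all $L^2$ gradients, by \eqref{tangent} and $\Psi\in H^1_0(\Omega)$, so it vanishes. We may therefore assume that for all $(t,x)\in[0,\infty)\times\Omega$,
\begin{equation}\label{BS}
u(t,x)=-\nabla^\perp\Psi(t,x)=\int_\Omega k(x,z)\,\omega(t,z)\,dz,\qquad k(x,z):=-\nabla_x^\perp G(x,z).
\end{equation}

The following interior estimates are standard. Here $\mu(r):=r\ln(e+\frac1r)$ and $\mu(0):=0$. This function is increasing and concave, and $\int_0^1\frac{dr}{\mu(r)}=\infty$.

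\begin{lemma}\label{L.int}
For each compact $K\subseteq\Omega$ there is $C_K$ such that for all $x,x'\in K$ we have $\int_\Omega|k(x,z)|\,dz\le C_K$ and
\[
\int_\Omega|k(x,z)-k(x',z)|\,dz+\int_K|k(z,x)-k(z,x')|\,dz\le C_K\,\mu(|x-x'|).
\]
\end{lemma}

So on each compact subset of $\Omega$, the field $u(t,\cdot)$ is bounded and log-Lipschitz, uniformly in $t$. Since $G(x,\cdot)$ and $k(x,\cdot)$ are integrable, weak-$*$ continuity of $\omega$ shows that $\Psi$ and $u$ are continuous in $t$. Hence $\Psi$, $\nabla\Psi$, and $u$ are continuous on $[0,\infty)\times\Omega$. By Osgood's theorem, through each $(s,x)\in[0,\infty)\times\Omega$ passes a unique maximal $C^1$ trajectory $t\mapsto X_t^{s,x}\in\Omega$ of $u$, with $X_s^{s,x}=x$. It can be continued, forward and backward within $[0,\infty)$, as long as it stays in a compact subset of $\Omega$. Of course, $X_t^x=X_t^{0,x}$.

\subsection{Estimates on the Green's function and confinement of trajectories}

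The next lemma is the heart of the proof. The one after it is a classical consequence of Koebe's theorems.

\begin{lemma}\label{L.key}
For all distinct $x,z\in\Omega$ and all $\eps\in(0,1]$,
\[
\int_\Omega|\nabla_yG(x,y)|\,|\nabla_yG(y,z)|\,dy\le G(x,z)\left(16+4\ln\frac1\eps\right)+\eps.
\]
\end{lemma}

\begin{lemma}\label{L.koebe}
For all $x\in\Omega$ we have $\int_\Omega G(x,z)\,dz\le|\Omega|\sqrt{d(x)/R}$.
\end{lemma}

If $M=0$, then $\omega_0\equiv0$, $u\equiv0$, and part (i) is trivial. So assume that $M>0$, and let
\[
P:=\frac{\Psi}{M|\Omega|},\qquad N(p):=p\,(5-\ln p)\quad\text{for $p\in(0,1]$},\qquad N(0):=0.
\]
Lemma~\ref{L.koebe} gives
\begin{equation}\label{Pd}
0\le P(t,x)\le\sqrt{d(x)/R}\le1.
\end{equation}
Multiply the inequality in Lemma~\ref{L.key} by $\omega(t,z)\ge0$ and integrate in $z$. By \eqref{BS},
\[
\int_\Omega|\nabla_yG(x,y)|\,|u(t,y)|\,dy\le M|\Omega|\left(P(t,x)\Big(16+4\ln\frac1\eps\Big)+\eps\right).
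\]
Taking $\eps:=P(t,x)$, or $\eps\to0$ if $P(t,x)=0$, we obtain
\begin{equation}\label{flux}
\int_\Omega|\nabla_yG(x,y)|\,|u(t,y)|\,dy\le4M|\Omega|\,N(P(t,x)).
\end{equation}

Now fix $x\in\Omega$. Choose $\chi_n\in C_c^\infty((0,\infty))$ with $0\le\chi_n\le1$ and $\chi_n\to1$ pointwise, and let $\phi_n(y):=\int_0^{G(x,y)}\chi_n(r)\,dr$. This function is constant near $x$ and has compact support, so it is admissible in \eqref{weak}. Moreover, $0\le\phi_n\le G(x,\cdot)$, $\phi_n\to G(x,\cdot)$ pointwise, and $|\nabla\phi_n|\le|\nabla_yG(x,\cdot)|$. We bound the right-hand side of \eqref{weak} using $\omega\le M$ and \eqref{flux}, and let $n\to\infty$ on the left-hand side. This yields
\begin{equation}\label{incr}
|P(t,x)-P(s,x)|\le4M\int_s^tN(P(\tau,x))\,d\tau\qquad\text{for all $0\le s\le t$}.
\end{equation}
Thus $p(t):=P(t,x)$ is locally Lipschitz and satisfies
\begin{equation}\label{diffineq}
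|p'|\le4MN(p)\quad\text{a.e.}
\end{equation}

The same is true for $p(t):=P(t,\gamma(t))$ when $\gamma$ is any trajectory of $u$. Indeed,
\[
p(t+h)-p(t)=\big[P(t+h,\gamma(t+h))-P(t,\gamma(t+h))\big]+\big[P(t,\gamma(t+h))-P(t,\gamma(t))\big],
\]
and both brackets are $O(|h|)$, locally uniformly in $t$. By \eqref{incr} and continuity of $P$, the first is at most $4MN(p(t))|h|+o(|h|)$ in absolute value. The second is $o(|h|)$, because $P(t,\cdot)$ is $C^1$ and $u\cdot\nabla P=0$.

Inequality \eqref{diffineq} says that $\ln(5-\ln p)$ is $4M$-Lipschitz on each interval where $p>0$. So if $p(s)>0$ for some $s$, then $p$ never vanishes, and
\begin{equation}\label{gron}
5-\ln p(t)\le e^{4M|t-s|}\,(5-\ln p(s))
\end{equation}
on the whole interval where $p$ is defined.

Since $M>0$, there is a time $s$ with $\omega(s,\cdot)\not\equiv0$, and then $P(s,\cdot)>0$ on $\Omega$. Applying \eqref{gron} at each fixed $x$, we see that $P>0$ on all of $[0,\infty)\times\Omega$. In particular $\omega_0\not\equiv0$, which proves that $\omega_0\equiv0$ forces $\omega\equiv0$. Applying \eqref{gron} along trajectories and using \eqref{Pd}, we get
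\begin{equation}\label{conf}
d(X_t^{s,x})\ge R\exp\left(-2e^{4M|t-s|}\big(5-\ln P(s,x)\big)\right).
\end{equation}
Hence every trajectory exists for all $t\in[0,\infty)$. Since $P$ is continuous and positive, \eqref{conf} also shows the following.
\begin{itemize}
\item[\bf (C)] For each $T>0$ and each compact $K_0\subseteq\Omega$, there is a compact $K\subseteq\Omega$ such that $X_t^{s,x}\in K$ for all $s,t\in[0,T]$ and $x\in K_0$.
\end{itemize}

\subsection{Transport, uniqueness, and conclusion of the proof}

Once {\bf (C)} is known, the boundary plays no further role. The next lemma is a statement of linear transport theory.

\begin{lemma}\label{L.transport}
If {\bf (C)} holds, then for each $t\ge0$ the map $x\mapsto X_t^x$ is an area-preserving homeomorphism of $\Omega$ onto itself, and $\omega(t,X_t^x)=\omega_0(x)$ for a.e.~$x\in\Omega$.
\end{lemma}

In particular, $M=\|\omega_0\|_{L^\infty}$. Since $P(0,\cdot)$ is bounded below by a positive constant on the compact set $\{d\ge\eps\}$, estimate \eqref{conf} with $s=0$ gives \eqref{rate} for all large $t$. This proves (i).

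To prove (ii), let $(\tilde\omega,\tilde u)$ be a second non-negative solution with initial value $\omega_0$. Part (i) and {\bf (C)} apply to it, and we denote its trajectories by $\tilde X_t^x$. Choose a compact $K_0\subseteq\Omega$ of positive area such that $\omega_0=a$ on $\Omega\setminus K_0$. Fix $T>0$, and let $K$ be as in {\bf (C)} for both solutions. Below, $t\in[0,T]$ and the constants $C$ do not depend on $t$.

By (i) and \eqref{BS},
\begin{equation}\label{diff}
u(t,z)-\tilde u(t,z)=\int_{K_0}\big(k(z,X_t^x)-k(z,\tilde X_t^x)\big)\,(\omega_0(x)-a)\,dx.
\end{equation}
Let $D(t):=\frac1{|K_0|}\int_{K_0}|X_t^x-\tilde X_t^x|\,dx$. Since $x\mapsto\tilde X_t^x$ preserves area and maps $K_0$ into $K$,
\begin{align*}
\int_{K_0}|u(t,X_t^x)-\tilde u(t,\tilde X_t^x)|\,dx
&\le\int_{K_0}|u(t,X_t^x)-u(t,\tilde X_t^x)|\,dx+\int_K|u(t,z)-\tilde u(t,z)|\,dz\\
&\le C\int_{K_0}\mu\big(|X_t^x-\tilde X_t^x|\big)\,dx\le C\mu(D(t)).
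\end{align*}
Here we used \eqref{diff} and Lemma~\ref{L.int}, and then Jensen's inequality. So $D(t)\le C\int_0^t\mu(D(s))\,ds$, and Osgood's lemma gives $D\equiv0$ on $[0,T]$. Then \eqref{diff} shows that $u=\tilde u$, and hence $\omega=\tilde\omega$, on $[0,T]\times\Omega$. As $T$ was arbitrary, this proves (ii). \qed

\section{Proofs of Lemmas \ref{L.int}--\ref{L.koebe}}\label{S.green}

We will use the familiar fact that if $E\subseteq\bbC$ has area $\pi\rho^2$ and $a\ne b$, then
\begin{equation}\label{elem}
\int_E\frac{d\xi}{|\xi-a|\,|\xi-b|}\le4\pi\int_0^\rho\frac{dr}{\max\{r,\frac12|a-b|\}}\le4\pi\left(1+\ln_+\frac{2\rho}{|a-b|}\right).
\end{equation}
Indeed, where $|\xi-a|\le|\xi-b|$ we have $|\xi-b|\ge\max\{|\xi-a|,\frac12|a-b|\}$. The resulting majorant is radially decreasing about $a$, so its integral over $E$ is at most its integral over $B(a,\rho)$. The region where $|\xi-b|\le|\xi-a|$ is treated in the same way.

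\subsection{Proof of Lemma \ref{L.key}}

Choose the Riemann mapping $\calT$ so that $\calT(x)=0$, and let
\[
w:=\calT(z),\qquad g:=\ln\frac1{|w|}=2\pi G(x,z),\qquad\sigma:=1-|w|^2=1-e^{-2g}\le\min\{1,2g\}.
\]
With $\xi=\calT(y)$, differentiation of \eqref{green} gives
\[
|\nabla_yG(x,y)|=\frac{|\calT'(y)|}{2\pi|\xi|},\qquad
|\nabla_yG(y,z)|=\frac{|\calT'(y)|}{2\pi}\,\frac{\sigma}{|\xi-w|\,|1-\bar w\xi|}.
\]
Since $d\xi=|\calT'(y)|^2dy$, the integral in the lemma equals
\[
I:=\frac\sigma{4\pi^2}\int_\bbD\frac{d\xi}{|\xi|\,|\xi-w|\,|1-\bar w\xi|}.
\]
Let $w^*:=1/\bar w$. Then
\[
\frac1{\xi(1-\bar w\xi)}=\frac1\xi-\frac1{\xi-w^*}\qquad\text{and}\qquad|w-w^*|=\frac\sigma{|w|}\ge\sigma.
\]
So \eqref{elem}, used with the pairs $(w,0)$ and $(w,w^*)$, yields
\[
I\le\frac\sigma\pi\left(2+\ln\frac2{|w|}+\ln\frac2\sigma\right)\le\frac\sigma\pi\left(\frac72+g+\ln\frac1\sigma\right)\le\frac1\pi\left(8g+\sigma\ln\frac1\sigma\right).
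\]
Finally,
\[
\sigma\ln\frac1\sigma=\sigma\ln\frac1\eps+\sigma\ln\frac\eps\sigma\le2g\ln\frac1\eps+\eps,
\]
and the claim follows from $g=2\pi G(x,z)$. \qed

\subsection{Proof of Lemma \ref{L.koebe}}

Keep the above notation, and let $\calS:=\calT^{-1}$. Koebe's growth and one-quarter theorems \cite[Theorem 1.3 and Corollary 1.4]{Po} state that a conformal map $\calS$ of $\bbD$ onto $\Omega$ satisfies
\[
|\calS(w)-\calS(0)|\le|\calS'(0)|\frac{|w|}{(1-|w|)^2}\qquad\text{and}\qquad|\calS'(0)|\le4d(\calS(0)).
\]
Since $(1-|w|)^2/|w|=4\sinh^2\frac g2\ge g^2$, we get $|z-x|\le4d(x)/g^2$. That is,
\[
G(x,z)\le\frac1\pi\sqrt{\frac{d(x)}{|x-z|}}.
\]
The integral in $z$ of the right-hand side over $\Omega$ is at most its integral over $B(x,R)$, which is $\frac43R^{3/2}\sqrt{d(x)}\le|\Omega|\sqrt{d(x)/R}$. \qed

\subsection{Proof of Lemma \ref{L.int}}

The function $H(x,z):=G(x,z)+\frac1{2\pi}\ln|x-z|$ is smooth on $\Omega\times\Omega$ and harmonic in each variable, and
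\[
k(x,z)=\frac{(x-z)^\perp}{2\pi|x-z|^2}-\nabla_x^\perp H(x,z).
\]
The maximum principle in $z$ gives $\ln d(x)\le2\pi H(x,z)\le\ln{\rm diam}\,\Omega$. By interior estimates for harmonic functions, $\nabla_xH(\cdot,z)$ is then bounded and Lipschitz on $K$, uniformly in $z\in\Omega$. By smoothness, $\nabla_xH$ is also Lipschitz on $K\times K$. So the second term in $k$ satisfies all the claimed bounds. The first term satisfies them by $\int_\Omega|x-z|^{-1}dz\le2\pi R$, the identity
\[
\left|\frac{x-z}{|x-z|^2}-\frac{x'-z}{|x'-z|^2}\right|=\frac{|x-x'|}{|x-z|\,|x'-z|},
\]
and \eqref{elem} with $E=\Omega$. \qed

\section{Proof of Lemma \ref{L.transport}}\label{S.transport}

By uniqueness of trajectories, $x\mapsto X_t^x$ is a bijection of $\Omega$ with inverse $x\mapsto X_0^{t,x}$. Fix $T\ge t$ and a compact $K_0\subseteq\Omega$. Let $K$ be as in {\bf (C)}, and let $\chi\in C_c^\infty(\Omega)$ be equal to $1$ near $K$. The field $-\nabla^\perp(\chi\Psi)$ is divergence-free, bounded, and log-Lipschitz on $\bbR^2$, uniformly in time. It is classical that the flow of such a field consists of area-preserving homeomorphisms (see, e.g., \cite[Section 8.2]{MB}). For starting points in $K_0$ and times in $[0,T]$, this flow coincides with that of $u$. As $K_0$ was arbitrary, the first claim follows.

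For the second claim, let $\eta_\delta$ be a standard mollifier supported in $B(0,\delta)$, and let $\omega_\delta:=\eta_\delta*\omega$, with the convolution taken in space. Let $K'\subseteq\Omega$ be a compact neighborhood of $K$, and let $\delta$ be small. By \eqref{weak} with $\phi=\eta_\delta(x-\cdot)$, the function $\omega_\delta$ is $C^1$ in $(s,x)$ for $x$ near $K$. Suppressing the time variable, we have there
\begin{align*}
r_\delta(x):=(\partial_s\omega_\delta+u\cdot\nabla\omega_\delta)(x)
&=\int\omega(x-z)\,\big(u(x)-u(x-z)\big)\cdot\nabla\eta_\delta(z)\,dz\\
&=\int\big(\omega(x-z)-\omega(x)\big)\big(u(x)-u(x-z)\big)\cdot\nabla\eta_\delta(z)\,dz,
\end{align*}
where the last equality uses $\nabla\cdot u=0$. Since $\int|z|\,|\nabla\eta_\delta(z)|\,dz$ does not depend on $\delta$, the Cauchy--Schwarz inequality gives
\[
\|r_\delta\|_{L^1(K)}\le C\|\nabla u\|_{L^2(K')}\sup_{|z|\le\delta}\|\omega(\cdot-z)-\omega\|_{L^2(K)}.
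\]
The norm $\|\nabla u\|_{L^2(K')}$ is bounded in time, by the interior $H^2$ estimate for $-\Delta\Psi=\omega$. So the right-hand side is bounded uniformly in $\delta$ and in time, and at each time it tends to $0$ as $\delta\to0$. Integrating along trajectories and using preservation of area, we obtain
\[
\int_{K_0}|\omega_\delta(t,X_t^x)-\omega_\delta(0,x)|\,dx\le\int_0^t\|r_\delta(s,\cdot)\|_{L^1(K)}\,ds\to0.
\]
Since $\omega_\delta(s,\cdot)\to\omega(s,\cdot)$ in $L^1(K)$ for $s=0$ and $s=t$, the left-hand side tends to $\int_{K_0}|\omega(t,X_t^x)-\omega_0(x)|\,dx$. This integral therefore vanishes for every $K_0$, and the proof is complete. \qed

\end{document}
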